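\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Unbounded and non-Lipschitz minimizers of uniformly convex
functionals with two components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimizers of smooth uniformly convex functionals of the gradient are
smooth if they have one component. The known unbounded minimizers have at
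least fourteen components, and the known singular minimizer with two
components is Lipschitz continuous. We show that two components are enough
to lose both boundedness and Lipschitz continuity. In every sufficiently
high dimension $n$ we construct complex-valued minimizers which are
scale-invariant up to a rotation of their values. They behave like
$|x|^{\gamma}$, where $\gamma$ is any non-zero complex number with
$\Re\gamma<1$ and $|\gamma|\leq n/32$. We also construct a minimizer from
$\R^{3}$ to $\R^{2}$ with unbounded gradient, for which both dimensions are
the smallest possible.
\end{abstract}

\noindent\textit{\small Keywords:} {\small Hilbert's nineteenth problem,
Elliptic systems, Singular minimizers, Spirals}\\
\textit{\small MSC class:} {\small 49N60, 35J47, 35B65, 35C06}

\section{Introduction}

We consider maps $u$ from the unit ball $B_1\subset\R^{n}$ to $\R^{m}$ which
minimize
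\begin{equation}
\int_{B_1}F(\nabla u)\,\rd x\,,\qquad F\in C^{\infty}(\R^{m\times n})\,,
\qquad C^{-1}\leq D^{2}F\leq C\,,\label{eq:F}
\end{equation}
among the $W^{1,2}$ maps with the same boundary values. By uniform convexity
the minimizer is unique, and it is characterized by the weak form of
\begin{equation}
\dive DF(\nabla u)=0\,.\label{eq:EL}
\end{equation}
Minimizers are smooth if $m=1$ \citep{DG,Nash} or $n=2$ \citep{Morrey}. They
are continuous if $n\leq4$, because they belong to $W^{2,p}_{\mathrm{loc}}$
for some $p>2$.

If $F$ is homogeneous of degree two for large gradients, then in that range
\eqref{eq:EL} is invariant under the scaling
$u(x)\mapsto\lambda^{-\alpha}u(\lambda x)$, for any $\alpha$. Among the
solutions invariant under this scaling, \citet{SY02} found non-Lipschitz
minimizers for $(n,m)=(3,5)$ and $(4,3)$, and unbounded minimizers for
$n\geq5$ and $m=n(n+1)/2-1\geq14$. \citet{MS} found a singular minimizer for
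$(n,m)=(3,2)$, but it is Lipschitz continuous. These works leave open how
many components are needed for a minimizer, or its gradient, to be
unbounded. In particular, they leave open whether the Lipschitz estimate of
the scalar theory survives for $m=2$.

We take $m=2$ and identify $\R^{2}$ with $\C$. If $F$ is also invariant under
the rotations $u\mapsto e^{i\phi}u$, the two symmetries can be combined, as
\citet{GW} did for the stationary Navier--Stokes equations in the plane. We
therefore look for minimizers such that
\begin{equation}
u(\lambda x)=\lambda^{\alpha}e^{ia\log\lambda}u(x)=\lambda^{\gamma}u(x)\,,
\qquad\gamma=\alpha+ia\,,\label{eq:sym}
\end{equation}
for all $\lambda>0$. We prove the following two theorems.

\begin{thm}\label{thm:high}
There exists $n_{0}$ with the following property. For all $n\geq n_{0}$ and
$\gamma\in\C\setminus\{0\}$ satisfying
\[
\Re\gamma<1\,,\qquad|\gamma|\leq\frac{n}{32}\,,
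\]
there exist an integrand $F$ on $\R^{2\times n}$ as in \eqref{eq:F},
invariant under the rotations of $\R^2$, and a smooth function
$g:S^{n-1}\to\C\setminus\{0\}$, such that $u(x)=|x|^{\gamma}g(x/|x|)$ is a
minimizer. This minimizer is unbounded if $\Re\gamma<0$. It is bounded and
discontinuous if $\Re\gamma=0$.
\end{thm}

\begin{thm}\label{thm:three}
There exists $\alpha_{0}<1$ such that for every $\alpha\in(\alpha_{0},1)$
there are an integrand $F$ on $\R^{2\times3}$ as in \eqref{eq:F} and a smooth
map $g:S^{2}\to\R^{2}$ for which $u(x)=|x|^{\alpha}g(x/|x|)$ is a minimizer
and $|\nabla u|$ is comparable to $|x|^{\alpha-1}$.
\end{thm}

\begin{rem}
One can add variables on which $u$ does not depend, and components which
vanish, by adding to $F$ the squares of the new entries. Hence non-Lipschitz
minimizers of \eqref{eq:F} exist if and only if $n\geq3$ and $m\geq2$.
Unbounded minimizers with $m$ components exist in some dimension if and only
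if $m\geq2$.
\end{rem}

\begin{rem}
We do not compute $n_{0}$. In particular, we do not decide whether a
minimizer with two components can be unbounded for $n=5$.
\end{rem}

The first singular minimizer of \eqref{eq:F} is due to \citet{Necas}, and
the dimensions were lowered by \citet{HLN} and \citet{SY00} before the works
quoted above. Except for that of \citet{MS}, these examples are equivariant
under a group acting transitively on the sphere, which is why they need many
components. From this line of work we take the strategy of choosing first
the map and its stress, and constructing $F$ afterwards.

Spirals have been used before in regularity theory. \citet{Frehse} used
complex exponents to obtain unbounded solutions of linear equations with
complex measurable coefficients, and \citet{Mooney} used spirals for
parabolic systems. In those problems the coefficients can be chosen point by
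point, whereas here they must come from a single convex function of the
gradient. Recently \citet{GT}, following a suggestion of Kirchheim and
\v{S}ver\'ak, obtained a Lipschitz spiraling minimizer from $\R^{2}$ to
$\R^{6}$ for a polyconvex functional which is not convex. The proof of
Theorem~\ref{thm:three} uses two earlier ideas. The first component is close
to a linear function and has degree slightly below one, as in the example of
\citet{Safonov}. The second component supplies convexity where the first one
lacks it, as in \citet{MS}.

In Section~\ref{sec:red} we show that $F$ exists as soon as the map and its
stress satisfy a two-point inequality, and we derive the ordinary
differential equations which this inequality imposes. In
Section~\ref{sec:res} we solve these equations and prove the inequality.
Section~\ref{sec:dis} describes the resulting minimizers.

\section{Reduction to ordinary differential equations}\label{sec:red}

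We write $r=|x|$ and $\mu=n-2+\gamma$. The letters $c$ and $C$ denote
positive constants which may change from line to line.

\subsection{Construction of the integrand}

We treat two cases together. In the \emph{real case}, $\gamma$ is real and
$\langle\cdot,\cdot\rangle$ is the Euclidean product of $\R^{2\times n}$. In
the \emph{complex case}, we identify $\R^{2\times n}$ with $\C^{n}$ and put
$\langle Y,Z\rangle=\sum_j\bar{Y}_{j}Z_{j}$. Scalars are real in the first
case and complex in the second.

\begin{prop}\label{prop:ext}
Let $1-n/2<\Re\gamma<1$. Let $u$ and $\sigma$ be smooth on
$\R^{n}\setminus\{0\}$, with values in $\R^{2}$ and $\R^{2\times n}$, and
suppose that $u(\lambda x)=\lambda^{\gamma}u(x)$,
$\sigma(\lambda x)=\lambda^{\gamma-1}\sigma(x)$ and $\dive\sigma=0$. Assume
that $E=\langle\sigma,\nabla u\rangle$ is real and positive, and that
\begin{equation}
\bigl|\langle\sigma(\omega),\nabla u(\tilde{\omega})\rangle\bigr|^{2}
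\leq\bigl(1-c\,d(\omega,\tilde{\omega})^{2}\bigr)E(\omega)E(\tilde{\omega})
\qquad\text{for all }\omega,\tilde{\omega}\in S^{n-1}\,.\label{eq:two}
\end{equation}
Here $d$ is the distance on the sphere or, if $\nabla u$ and $\sigma$ are
odd, the distance on the projective space. Then $u$ is a minimizer for some
$F$ as in \eqref{eq:F}. In the complex case $F$ can be chosen invariant under
rotations.
\end{prop}

\begin{proof}
On the sphere put $X=\nabla u/\sqrt{E}$ and $S=\sigma/\sqrt{E}$, so that
$\langle S,X\rangle=1$. For $\eta>0$, the quadratic forms
\[
q_{\omega}(Y)=\bigl|\langle S(\omega),Y\rangle\bigr|^{2}
+\eta\,\bigl|Y-\langle S(\omega),Y\rangle X(\omega)\bigr|^{2}
\]
are positive definite, uniformly in $\omega$. They are smoothly parameterized
by the sphere or by the projective space, according to the choice of $d$. At
$Y=X(\tilde{\omega})$ the second term is at most $C\eta d^{2}$. So by
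\eqref{eq:two} we can fix $\eta$ such that
\[
q_{\omega}(X(\tilde{\omega}))\leq1-c\,d(\omega,\tilde{\omega})^{2}\,,\qquad
q_{\tilde{\omega}}(X(\tilde{\omega}))=1\,.
\]
The function $F_{0}=\frac{1}{2}\max_{\omega}q_{\omega}$ is uniformly convex,
and $F_{0}(\lambda Y)=|\lambda|^{2}F_{0}(Y)$ for all scalars $\lambda$. At
$Y=X(\tilde{\omega})$ the maximum is attained only at $\tilde{\omega}$ and is
non-degenerate. By the implicit function theorem, $F_{0}$ is smooth on an
open cone containing
$\mathcal{C}=\{\lambda X(\omega):\lambda\neq0,\ \omega\in S^{n-1}\}$, and
$DF_{0}(\lambda X(\omega))=\lambda S(\omega)$. Hence
$DF_{0}(\nabla u)=\sigma$ in $\R^n\setminus\{0\}$.

It remains to smooth $F_{0}$ elsewhere. Let $F_{0}^{\delta}(Y)$ be the
average of $F_{0}(AY)$ over $A\in GL(2n,\R)$, with respect to a smooth
probability density supported within distance $\delta$ of the identity. This
function is homogeneous of degree two, smooth for $Y\neq0$, and uniformly
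convex with a constant independent of small $\delta$. It tends to $F_{0}$ in
$C^{2}_{\mathrm{loc}}$ on the open cone above. Let $\chi$ be a smooth cut-off
of degree zero, supported in that cone and equal to one near $\mathcal{C}$.
For small $\delta$, the function $F_{1}=\chi F_{0}+(1-\chi)F_{0}^{\delta}$
satisfies $c\leq D^{2}F_{1}\leq C$ away from the origin.

Finally choose $\eta_{1}>0$ with $2\eta_{1}|Y|^{2}\leq F_{1}$, and put
$F=M(F_{1},\eta_{1}|Y|^{2}+\eta_{2})$. Here $M(a_1,a_2)$ is a mollification
of $\max(a_1,a_2)$ which equals it for $|a_1-a_2|\geq\eta_{2}/2$. Since $M$
is convex, with non-negative partial derivatives of sum one, $F$ satisfies
\eqref{eq:F}. As $\Re\gamma<1$, the gradient of $u$ is bounded away from zero
in $B_1$. For small $\eta_{2}$ we therefore have $F=F_{0}$ near the set of
all $\lambda\nabla u(x)$ with $x\in B_1\setminus\{0\}$ and $|\lambda|=1$. In
the complex case we may average $F(e^{i\phi}Y)$ over $\phi$ without
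affecting this.

We have $u\in W^{1,2}(B_1)$. Moreover $\dive\sigma=0$ holds weakly across the
origin, because $r^{n-1}|\sigma|\to0$ there. Thus $u$ solves \eqref{eq:EL}
and is a minimizer.
\end{proof}

Since \eqref{eq:two} is an equality for $\tilde{\omega}=\omega$, the first
derivatives of its two sides must agree there. This gives the differential
equations of the next two subsections.

\subsection{The equation in high dimensions}

Here we are in the complex case. Let $k=\lceil n/2\rceil$, $l=n-k$,
$x=(x_{+},x_{-})\in\R^{k}\times\R^{l}$, and
\[
\rho=|x_{+}|\,,\qquad s=|x_{-}|\,,\qquad\tau=\log\frac{\rho}{s}\,,\qquad
\xi=\tanh\tau=\frac{\rho^{2}-s^{2}}{r^{2}}\,.
\]
A prime denotes $\rd/\rd\tau=(1-\xi^{2})\,\rd/\rd\xi$. The unknowns are two
smooth complex functions $v$ and $f$ of $\xi\in[-1,1]$, such that $w=v+f$
does not vanish and
\begin{equation}
v(\pm1)=\pm1\,,\qquad f(\pm1)=\frac{l-k\pm(2-\bar{\gamma})}{\bar{\mu}}\,.
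\label{eq:bc}
\end{equation}
We define
\begin{align*}
u&=(\rho s)^{\gamma/2}G(\tau)\,,&\frac{G'}{G}&=\frac{\gamma v}{2}\,,\\
\bar{\sigma}&=(\rho s)^{\bar{\gamma}/2-1}\Lambda(\tau)
\bigl((f+1)x_{+}+(f-1)x_{-}\bigr)\,,&
\frac{\Lambda'}{\Lambda}&=-\frac{\bar{\mu}f+k-l}{2}\,,
\end{align*}
where $x_{\pm}$ are regarded as vectors of $\R^n$. Since
$\rho s=r^{2}/(2\cosh\t\tau)$, conditions \eqref{eq:bc} imply that
$r^{-\gamma}u$ and $r^{2-\bar\gamma}(\rho s)^{\bar{\gamma}/2-1}\Lambda$ are
smooth non-vanishing functions of $\xi\in[-1,1]$. So $u$ and $\sigma$ are
smooth on $\R^{n}\setminus\{0\}$. Direct computation gives
\begin{gather*}
\nabla u=\frac{\gamma u}{2}\Bigl((1+v)\frac{x_{+}}{\rho^{2}}
+(1-v)\frac{x_{-}}{s^{2}}\Bigr)\,,\qquad
E=\gamma(\rho s)^{\Re\gamma-1}\Lambda Gw\,,\\
\dive\bar{\sigma}=(\rho s)^{\bar{\gamma}/2-1}
\bigl(2\Lambda'+(\bar{\mu}f+k-l)\Lambda\bigr)=0\,.
\end{gather*}

Take two points $x$ and $\tilde{x}$ with $\rho s=\tilde{\rho}\tilde{s}=1$,
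and let $c_{\pm}$ be the cosine of the angle between $x_{\pm}$ and
$\tilde{x}_{\pm}$. A tilde marks quantities evaluated at $\tilde{x}$. Then
\begin{equation}
\langle\sigma,\nabla\tilde{u}\rangle=\frac{\gamma}{2}\Lambda\tilde{G}
\Bigl(c_{+}(1+f)(\tilde{v}+1)e^{(\tau-\tilde{\tau})/2}
+c_{-}(1-f)(\tilde{v}-1)e^{(\tilde{\tau}-\tau)/2}\Bigr)\,.\label{eq:pair}
\end{equation}
Let $D(\tau,\tilde{\tau})$ be the value of \eqref{eq:pair} for $c_{\pm}=1$.
On the diagonal $\tilde{\tau}=\tau$,
\[
\partial_{\tau}\log D=\frac{\Lambda'}{\Lambda}+\frac{2f'+1+fv}{2w}\,,\qquad
\partial_{\tilde{\tau}}\log D=\frac{\gamma v}{2}+\frac{2v'-1-fv}{2w}\,.
\]
We require these two numbers to be complex conjugate, that is,
\begin{equation}
\bar{\mu}f+\bar{\gamma}\bar{v}+k-l
=2\Re\frac{1+fv+f'-v'}{w}+2i\Im\frac{w'}{w}\,.\label{eq:ode}
\end{equation}
If \eqref{eq:ode} holds, the argument of $D(\tau,\tau)$ is constant, so we
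can normalize $\Lambda$ to have $E>0$. Moreover the function
\begin{equation}
\Gamma(\tau,\tilde{\tau})=\log\frac{\sqrt{D(\tau,\tau)
D(\tilde{\tau},\tilde{\tau})}}{|D(\tau,\tilde{\tau})|}\label{eq:Gamma}
\end{equation}
then vanishes on the diagonal together with its first derivatives.

\subsection{The equation in three dimensions}

Here we are in the real case, with $\gamma=\alpha$ and $\mu=\alpha+1$. We
write $x=(x_{h},x_{3})$, $\rho=|x_{h}|$, $e_{\rho}=x_{h}/\rho$ and
$t=x_{3}/\rho$, and a prime denotes $\rd/\rd t$. To two real functions $G$
and $V$ of $t$ we associate the scalar function $\rho^{\alpha}G$ and the
divergence-free field
\[
\rho^{\alpha-1}\bigl(V'e_{\rho}+(tV'-\mu V)e_{3}\bigr)\,.
\]
The gradient of the function is
$\rho^{\alpha-1}\bigl((\alpha G-tG')e_{\rho}+G'e_{3}\bigr)$. If $X$ and $S$
denote this gradient and this field at $\rho=1$, then
\[
S'\cdot X-S\cdot X'=\cB(V,G):=\alpha V''G+\mu VG''-(2\alpha-1)V'G'\,.
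\]
Let $(u_{j},\sigma_{j})$ be associated to $(G_{j},V_{j})$ for $j=1,2$. We
take
\begin{equation}
\alpha=1-\varepsilon\,,\qquad u=(u_{1},\varepsilon u_{2})\,,\qquad
\sigma=(\sigma_{1},\varepsilon K\sigma_{2})\,,\label{eq:ansatz3}
\end{equation}
with $K$ large and $\varepsilon$ small. The equation
\begin{equation}
\cB(V_{1},G_{1})+\varepsilon^{2}K\,\cB(V_{2},G_{2})=0\label{eq:ode3}
\end{equation}
is equivalent to the identity of one-forms
$\langle\rd\sigma,\nabla u\rangle=\langle\sigma,\rd\nabla u\rangle$. Indeed,
the two sides agree in the radial direction by homogeneity, and both vanish
in the azimuthal direction.

The following notation will be convenient. Let $L(\omega,\tilde{\omega})$ be
smooth on $S^{2}\times S^{2}$ and invariant under the simultaneous action of
$O(2)$ on $\omega_{h}$ and $\tilde{\omega}_{h}$. The one-form
$\rd_{\tilde{\omega}}L|_{\tilde{\omega}=\omega}$ is $O(2)$-invariant, so it
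is the differential of a function $\Phi$ of the latitude. We put
\[
\cG[L](\omega,\tilde{\omega})=\Phi(\tilde{\omega})-\Phi(\omega)
-L(\omega,\tilde{\omega})+L(\omega,\omega)\,.
\]
The operator $\cG$ is linear, and it annihilates functions of $\omega$ alone
and of $\tilde{\omega}$ alone. Since $\cG[L]$ vanishes to second order on the
diagonal,
\begin{equation}
|\cG[L]|\leq C\|L\|_{C^{2}}\,d(\omega,\tilde{\omega})^{2}\,.\label{eq:Gbound}
\end{equation}
Suppose that \eqref{eq:ode3} holds and that
$D=\langle\sigma(\omega),\nabla u(\tilde{\omega})\rangle$ is positive. For
$L=\log D$ we then have $\Phi=\frac{1}{2}\log E$, so \eqref{eq:two} follows
from
\begin{equation}
\cG[\log D]=\log\frac{\sqrt{E(\omega)E(\tilde{\omega})}}
{D(\omega,\tilde{\omega})}\geq c\,d(\omega,\tilde{\omega})^{2}\,.
\label{eq:goal3}
\end{equation}

\section{Resolution of the differential equations}\label{sec:res}

\subsection{Proof of Theorem~\ref{thm:high}}

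In this subsection $O(\cdot)$ refers to the norm of $C^{2}([-1,1])$ in the
variable $\xi$, uniformly in $n$ and in $|\gamma|\leq n/32$.

\paragraph{An approximate solution.}
Let $\kappa=\gamma/(n+\gamma)$, so that $|\kappa|\leq1/31$, and let
\[
v_{*}=\coth\Bigl(\tau+\frac{i\pi}{8}\Bigr)
=\frac{1+i\xi\tan(\pi/8)}{\xi+i\tan(\pi/8)}\,.
\]
This is a smooth function of $\xi\in[-1,1]$, with $v_{*}(\pm1)=\pm1$ and
\begin{equation}
1\leq|v_{*}|\leq\cot\frac{\pi}{8}<2.42\,,\qquad
|v_{*}'|\leq\frac{1}{\sin^{2}(\pi/8)}<6.83\,.\label{eq:vstar}
\end{equation}
The values of $f(\pm1)$ in \eqref{eq:bc} differ from $\mp\bar{\kappa}$ by at
most $C/n$. So we can add to $-\bar{\kappa}\bar{v}_{*}$ an affine function of
$\xi$ of size $O(1/n)$ to obtain a function $f_{*}$ satisfying
\eqref{eq:bc}. Then
\[
\bar{\mu}f_{*}+\bar{\gamma}\bar{v}_{*}+k-l=O(1)\,,
\]
and $w_{*}=v_{*}+f_{*}$ satisfies $|w_{*}|\geq0.9$ for large $n$. We write
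$w_{*}=|w_{*}|e^{i\psi}$ with $\psi$ smooth.

\paragraph{The exact solution.}
Equation \eqref{eq:ode} is one complex equation for two complex unknowns, and
we use this freedom to remove the derivatives from it. We set
\[
f=f_{*}+e^{i\psi}h\,,\qquad v=v_{*}+e^{i\psi}\bar{h}\,,
\]
with $h$ complex and $|h|\leq1/10$. Then $w=e^{i\psi}(|w_{*}|+2\Re h)$, so
$\Im(w'/w)=\psi'$. Also $f-v=f_{*}-v_{*}+2ie^{i\psi}\Im h$, so the term of
$(f'-v')/w$ which contains $h'$ is purely imaginary. Consequently
\eqref{eq:ode} becomes the pointwise equation
\begin{multline}
\bigl(\bar{\mu}e^{i\psi}+\bar{\gamma}e^{-i\psi}\bigr)h
=2\,\frac{\Re\bigl(e^{-i\psi}(1+fv+f_{*}'-v_{*}')\bigr)-2\psi'\Im h}
{|w_{*}|+2\Re h}\\
+2i\psi'-\bigl(\bar{\mu}f_{*}+\bar{\gamma}\bar{v}_{*}+k-l\bigr)\,.
\label{eq:alg}
\end{multline}
The coefficient on the left has modulus at least $n/2$, and its inverse is
$O(1/n)$. The right-hand side is a smooth function of $(\xi,h)$, whose
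derivatives of each order are bounded independently of $n$ and $\gamma$. For
large $n$, the contraction principle and the implicit function theorem give a
unique solution with $|h|\leq1/10$. It is smooth in $\xi$ and $h=O(1/n)$.

At $\xi=\pm1$ all primed quantities vanish, and for $h=0$ both sides of
\eqref{eq:ode} equal $\pm2$. By uniqueness $h(\pm1)=0$. Thus $(v,f)$ is an
exact solution of \eqref{eq:bc} and \eqref{eq:ode}.

\paragraph{The two-point inequality.}
Define $y(\tau)$ and $z(\tau)$ by
\[
e^{2y}=e^{-\tau}\,\frac{v+1}{v-1}\,,\qquad z=\frac{\tau}{2}+\artanh f\,.
\]
The functions $v_{*}\mp1$ vanish only at $\xi=\pm1$, to first order, and
$v-v_{*}=O(1/n)$ vanishes there too. Hence we can take
$y=\tau/2+i\pi/8+O(1/n)$. For large $n$, \eqref{eq:vstar} gives $|f|\leq0.08$
and $|f'|\leq0.23$, and therefore
\[
|\artanh f|\leq0.081\,,\qquad\Bigl|z'-\frac{1}{2}\Bigr|\leq\frac{1}{4}\,,
\qquad|\arg z'|\leq\frac{\pi}{6}\,.
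\]
Put $\zeta=z(\tau)+y(\tilde{\tau})$. Then $\Re\zeta-(\tau+\tilde{\tau})/2$ is
bounded, and for large $n$
\begin{equation}
2|\Im\zeta|\leq0.96\,,\qquad
2|\Im\zeta|+|\arg z'(\tau)|+|\arg y'(\tilde{\tau})|\leq\frac{3}{2}
<\frac{\pi}{2}\,.\label{eq:angles}
\end{equation}
By \eqref{eq:pair}, $\langle\sigma,\nabla\tilde{u}\rangle$ is the product of
$c_{+}e^{\zeta}+c_{-}e^{-\zeta}$ with a non-vanishing function of $\tau$ and
a non-vanishing function of $\tilde{\tau}$.

The ratio of the two sides of \eqref{eq:two} does not change when either
point is rescaled. So we now take the points on the unit sphere, with
$\rho=\sin\theta$ and $s=\cos\theta$. We may assume $0<\theta,\tilde\theta<\pi/2$,
since the remaining cases follow by continuity. Note that
$\rd\theta=\rd\tau/(2\cosh\tau)$.

First let $c_{\pm}=1$. We have $|\arg\cosh\zeta|\leq|\Im\zeta|$, so
\eqref{eq:angles} yields
\[
-\partial_{\tau}\partial_{\tilde{\tau}}\Gamma
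=\Re\frac{z'(\tau)\,y'(\tilde{\tau})}{\cosh^{2}\zeta}
\geq\frac{c}{\cosh^{2}\frac{\tau+\tilde{\tau}}{2}}
\geq\frac{c}{\cosh\tau\cosh\tilde{\tau}}\,.
\]
Since \eqref{eq:Gamma} vanishes on the diagonal with its first derivatives,
two integrations give $\Gamma\geq c(\theta-\tilde{\theta})^{2}$. Hence
\begin{equation}
e^{-2\Gamma}\leq1-c\sin^{2}(\theta-\tilde{\theta})\,.\label{eq:merid}
\end{equation}

For general $c_{\pm}$, let $A_{+}=\rho\tilde{\rho}$ and $A_{-}=s\tilde{s}$.
Then $A_{+}+A_{-}=\cos(\theta-\tilde{\theta})$ and
$c_{+}A_{+}+c_{-}A_{-}=\omega\cdot\tilde{\omega}$. The number $e^{2\Re\zeta}$
is comparable to $A_{+}/A_{-}$, and $\cos(2\Im\zeta)\geq1/2$. Therefore
\begin{align*}
|e^{\zeta}+e^{-\zeta}|^{2}-|c_{+}e^{\zeta}+c_{-}e^{-\zeta}|^{2}
&\geq c\Bigl((1-c_{+}^{2})\frac{A_{+}}{A_{-}}
+(1-c_{-}^{2})\frac{A_{-}}{A_{+}}+2(1-c_{+}c_{-})\Bigr)\\
&=c\,\frac{\cos^{2}(\theta-\tilde{\theta})-(\omega\cdot\tilde{\omega})^{2}}
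{A_{+}A_{-}}\,,
\end{align*}
while $|e^{\zeta}+e^{-\zeta}|^{2}\leq C/(A_{+}A_{-})$. Together with
\eqref{eq:merid}, this gives
\[
\frac{|\langle\sigma,\nabla\tilde{u}\rangle|^{2}}{E\tilde{E}}
\leq e^{-2\Gamma}\Bigl(1-c\bigl(\cos^{2}(\theta-\tilde{\theta})
-(\omega\cdot\tilde{\omega})^{2}\bigr)\Bigr)
\leq1-c\bigl(1-(\omega\cdot\tilde{\omega})^{2}\bigr)\,.
\]
The fields $\nabla u$ and $\sigma$ are odd, and this is \eqref{eq:two} for
the projective distance. Proposition~\ref{prop:ext} now proves
Theorem~\ref{thm:high}.\qed

\subsection{Proof of Theorem~\ref{thm:three}}

We use the harmonic function $r^{\alpha}P_{\alpha}(x_{3}/r)$, where
$P_{\alpha}$ is the Legendre function. It is smooth on
$\{x_3\geq0\}\setminus\{0\}$, jointly with $\alpha$. The classical formula
for the derivative of $P_{\alpha}$ with respect to the degree gives
\begin{equation}
r^{\alpha}P_{\alpha}(x_{3}/r)
=x_{3}-\varepsilon\Bigl(x_{3}\log\frac{r+x_{3}}{2}+x_{3}-r\Bigr)
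+O(\varepsilon^{2})\,.\label{eq:legendre}
\end{equation}
Write this function as $\rho^{\alpha}H(t)$. Its gradient is divergence-free,
and it is the field associated to $U=\bigl(t(\alpha H-tH')-H'\bigr)/\mu$. In
particular $\cB(U,H)=0$. For $\varepsilon=0$ we have $H=t$ and $U=-1/2$.

\paragraph{The second component.}
Let $p$ and $\beta$ be smooth even functions with the following properties
for $t\geq0$.
\begin{itemize}
\item $p$ is non-increasing, $p=1$ on $[0,1]$, and $p=0$ on $[2,\infty)$.
\item $\beta>0$ on $[0,1)$, $\beta\leq0$ on $[4,5]$, and $\beta=0$
elsewhere. Moreover $\int_{4}^{5}\beta=-\frac{1}{2}\int_{0}^{1}\beta$.
\end{itemize}
Put $b=\int_{0}^{\infty}\beta>0$ and $b_{1}=2\int_{0}^{\infty}p$. Let $V_{0}$
be the odd function with $V_{0}'=-p$. Let $G_{0}$ be the even function with
$G_{0}''=\beta$ and $G_{0}=bt$ for $t\geq5$. We choose a smooth cut-off
$\chi_{1}$ which vanishes for $t\leq5$ and equals one for $t\geq6$. For
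$t\geq0$ we set
\[
G_{2}=G_{0}+b\,\chi_{1}\,(H-t)\,,\qquad
V_{2}=V_{0}+b_{1}\chi_{1}\,\Bigl(U+\frac{1}{2}\Bigr)\,,
\]
and we extend $G_{2}$ evenly and $V_{2}$ oddly. For $t\geq6$ these functions
equal $bH$ and $b_{1}U$. So $u_{2}$ and $\sigma_{2}$ are smooth on the
sphere, jointly with $\varepsilon$, and $\cB(V_{2},G_{2})$ is odd and
vanishes for $|t|\geq6$.

\paragraph{The first component.}
Let $\chi_{0}$ be a smooth even cut-off which vanishes near $0$ and equals
one for $|t|\geq1/2$. Let $\phi\geq0$ be smooth, even, non-zero and supported
in $(-1/2,1/2)$. With a parameter $\nu\in\R$, we set
\[
V_{1}=-\frac{1}{2}+\chi_{0}\,\Bigl(U(|t|)+\frac{1}{2}\Bigr)
+\varepsilon\nu\phi\,.
\]
For small $\varepsilon$, \eqref{eq:ode3} is a regular linear equation for
$G_{1}$ on $[0,6]$. Let $G_{1}$ be the solution which equals $H$ for
$t\geq6$. It depends smoothly on $(\varepsilon,\nu)$ and equals $t$ for
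$\varepsilon=0$.

Write $V_{1}=-1/2+\varepsilon W+O(\varepsilon^{2})$ and
$G_{1}=t+\varepsilon J+O(\varepsilon^{2})$. The terms of order $\varepsilon$
in \eqref{eq:ode3} give $J''=tW''-W'$. Hence $J$ does not depend on $K$, and
$G_{1}=H+O(\varepsilon^{2})$ for $t\geq1/2$. Moreover $J(0)$ is an affine
function of $\nu$, with slope
\[
\int_{0}^{\infty}t\,(t\phi''-\phi')\,\rd t=3\int_{0}^{\infty}\phi\,\rd t>0\,.
\]
The implicit function theorem, applied to $G_{1}(0)/\varepsilon$, gives a
smooth function $\nu(\varepsilon)$ for which $G_{1}(0)=0$, and $\nu(0)$ does
not depend on $K$. Since $V_{1}$ is even and $\cB(V_{2},G_{2})$ is odd, the
odd extension of $G_{1}$ is a smooth solution of \eqref{eq:ode3} on $\R$.

Near the poles $u_{1}$ is harmonic and $\sigma_{1}=\nabla u_{1}$. So on the
whole sphere
\[
\nabla u_{1}=e_{3}+\varepsilon Y\,,\qquad
\sigma_{1}=e_{3}+\varepsilon\Sigma\,,
\]
with $Y$ and $\Sigma$ smooth in $(\omega,\varepsilon)$. At $\varepsilon=0$
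these two fields do not depend on $K$. By \eqref{eq:legendre} their
horizontal parts then satisfy
\begin{equation}
Y_{h}=\Sigma_{h}=\pm\frac{\omega_{h}}{1+|\omega_{3}|}\qquad
\text{on the caps }\pm t\geq\frac{1}{2}\,.\label{eq:stereo}
\end{equation}

\paragraph{The two-point inequality.}
For fixed $K$, we have in $C^{2}(S^{2}\times S^{2})$
\[
\log D=\varepsilon(\Sigma_{3}+\tilde{Y}_{3})
-\frac{\varepsilon^{2}}{2}(\Sigma_{3}^{2}+\tilde{Y}_{3}^{2})
+\varepsilon^{2}(L_{1}+KL_{2})+O(\varepsilon^{3})\,.
\]
Here $L_{1}=\Sigma_{h}(\omega)\cdot Y_{h}(\tilde{\omega})$ and
$L_{2}=\sigma_{2}(\omega)\cdot\nabla u_{2}(\tilde{\omega})$, both evaluated
at $\varepsilon=0$. The first two terms are annihilated by $\cG$. By
\eqref{eq:Gbound}, inequality \eqref{eq:goal3} holds for all small
$\varepsilon>0$ as soon as
\begin{equation}
\cG[L_{1}]+K\cG[L_{2}]\geq c\,d^{2}\,.\label{eq:sum}
\end{equation}

Let $\mathcal{O}$ be the open set of pairs of points which lie both in the
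cap $t>1/2$ or both in the cap $t<-1/2$, poles included. On each cap
\eqref{eq:stereo} is a stereographic projection. So on $\mathcal{O}$ we have
$\cG[L_{1}]=\frac{1}{2}|Y_{h}-\tilde{Y}_{h}|^{2}\geq c\,d^{2}$, while
$\cG[L_{1}]\geq-C\,d^{2}$ everywhere. Therefore \eqref{eq:sum} holds for
large $K$ provided
\begin{equation}
\cG[L_{2}]\geq0\quad\text{everywhere}\,,\qquad
\cG[L_{2}]\geq c\,d^{2}\quad\text{outside }\mathcal{O}\,.\label{eq:helper}
\end{equation}

We now prove \eqref{eq:helper}. At $\varepsilon=0$ and for $t\geq0$, the
components of $\sigma_{2}$ and $\nabla u_{2}$ along $(e_{\rho},e_{3})$ are
\[
S=\Bigl(-p(t),\;2\int_{0}^{t}p-tp(t)\Bigr)\,,\qquad
X=\Bigl(\int_{t}^{\infty}s\beta(s)\,\rd s,\;\int_{0}^{t}\beta\Bigr)\,.
\]
They are constant for $t\geq5$. The first components are even in $t$ and
non-positive, and they are negative for $|t|\leq1$. The second components are
odd in $t$ and positive for $t>0$. If $\varphi$ is the difference of the
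longitudes of the two points, then
\[
\cG[L_{2}]=\Delta(t,\tilde{t})
+S_{\rho}(t)X_{\rho}(\tilde{t})\,(1-\cos\varphi)\,,
\]
and the last term is non-negative. Using $X'(s)=\beta(s)(-s,1)$, we find
\[
\Delta(t,\tilde{t})=\int_{t}^{\tilde{t}}\bigl(S(s)-S(t)\bigr)\cdot X'(s)\,\rd s
=\int_{t}^{\tilde{t}}\beta(s)N(t,s)\,\rd s\,,\qquad
N(t,s)=2\int_{t}^{s}p-(s-t)\,p(t)\,.
\]
For $t\geq0$, the function $N$ has the following signs on the support of
$\beta$.
\begin{itemize}
\item If $t<s\leq1$, then $N=s-t>0$.
\item If $t<s$ and $s\geq4$, then $N\leq p(t)\bigl(2(2-t)_{+}-(s-t)\bigr)\leq0$.
\item If $0\leq s<t$ and $s\leq1$, then $N\leq-\int_{s}^{t}p<0$.
\item If $4\leq s<t$, then $N=0$.
\end{itemize}
Hence $\Delta(t,\tilde{t})\geq0$ for $t,\tilde{t}\geq0$, with strict
inequality if $t\neq\tilde{t}$ and $\min(t,\tilde{t})<1$. The remaining cases
follow from the identities
\[
\Delta(-t,-\tilde{t})=\Delta(t,\tilde{t})\,,\qquad
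\Delta(t,-\tilde{t})=\Delta(t,\tilde{t})+2S_{3}(t)X_{3}(\tilde{t})\,.
\]
Thus $\cG[L_{2}]\geq0$ everywhere, and it is positive at every pair of
distinct points outside $\mathcal{O}$. The pairs on the diagonal which lie
outside $\mathcal{O}$ have $|t|\leq1/2$. Near them
$\Delta=\int_{t}^{\tilde{t}}\beta(s)(s-t)\,\rd s\geq c(t-\tilde{t})^{2}$ and
$S_{\rho}(t)X_{\rho}(\tilde t)\geq c$, so $\cG[L_{2}]\geq c\,d^{2}$. Since
the complement of $\mathcal{O}$ is compact, \eqref{eq:helper} follows.

We fix $K$ large, and then take any sufficiently small $\varepsilon>0$.
Proposition~\ref{prop:ext} applies to \eqref{eq:ansatz3}. Since
$\nabla u_{1}=e_{3}+O(\varepsilon)$ on the sphere, $|\nabla u|$ is comparable
to $r^{\alpha-1}$. This proves Theorem~\ref{thm:three}.\qed

\section{Discussion of the minimizers}\label{sec:dis}

For fixed $\gamma$ and large $n$, the minimizer of Theorem~\ref{thm:high} is,
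up to a constant factor,
\[
u(x)=\bigl(e^{i\pi/8}|x_{+}|^{2}-e^{-i\pi/8}|x_{-}|^{2}\bigr)^{\gamma/2}
\bigl(1+O(1/n)\bigr)\,.
\]
Without the two phases this expression would be singular or vanish on the
cone $|x_{+}|=|x_{-}|$. With them, the quadratic form passes around zero in
the complex plane. The second component is needed for exactly this reason.
Indeed \eqref{eq:bc} forces $w$ to go from a value near $-1$ to a value near
$1$, and positivity of $E$ forbids it to vanish, so $w$ cannot be real.

The parameter $a=\Im\gamma$ makes the values of $u$ turn along each ray. For
$\Re\gamma<0$ and $a\neq0$, they run out to infinity on a logarithmic spiral
as $x\to0$. For $\gamma=ia$ they go around a circle infinitely often, so the
blow-ups of $u$ at the origin are not unique and none of them is homogeneous.
This bounded discontinuous minimizer exists in our family only because of the
rotation, since $\gamma=0$ gives a constant. For real $\gamma<0$ the
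minimizer is homogeneous, and the rotations enter through the invariance of
$F$, which is what leads to the single complex equation \eqref{eq:ode}.

For $\gamma=-n/32$ the minimizer does not belong to $L^{32}$. The interior
$W^{2,2}$ estimate implies that a minimizer of size $|x|^{\alpha}$ must have
$\alpha\geq2-n/2$. So two components already produce the strongest possible
singularities, up to a constant factor in the exponent. We have not tried to
optimize this factor.

In three dimensions the rotation is not used. Its role in breaking exact
one-homogeneity is played by the factor $r^{-\varepsilon}$, which appears in
\eqref{eq:legendre} as a logarithm. By \eqref{eq:stereo} this logarithm makes
the gradient of the first component non-degenerate at the poles, where the
second component provides no convexity. Two questions remain: the smallest
dimension $n\geq5$ in which a minimizer with two components can be unbounded,
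and the optimal H\"older exponent of such minimizers for $n=3$.

\end{document}
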